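# Hedgehogs and small cycles of entire functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** R. Pérez-Marco constructed holomorphic germs having a Cremer point without small cycles, and determined the rotation numbers for which such germs exist. We show that for each of these rotation numbers the example can be taken to be a transcendental entire function. This comes from a realization theorem: every hedgehog of a holomorphic germ occurs, with its dynamics, for some transcendental entire function, up to a quasiconformal map of arbitrarily small dilatation. We also obtain, for every non-Brjuno rotation number, an entire function with a sequence of attracting cycles shrinking to a Cremer point.

## 1. Introduction

Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be holomorphic near the origin. Throughout the paper the *rotation number* $\alpha$ is irrational, and $p_n/q_n$ are its convergents. The origin is a *Siegel point* if $f$ is conformally conjugate near $0$ to its linear part, and a *Cremer point* otherwise. It has *small cycles* if each of its neighborhoods contains a whole periodic orbit other than $\{0\}$.

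Small cycles are the classical obstruction to linearization. By the theorems of Siegel and Brjuno, the origin is a Siegel point whenever $\sum q_n^{-1}\log q_{n+1}<\infty$. Yoccoz [Yo] proved that if this series diverges, then $e^{2\pi i\alpha}z+z^2$ has small cycles. Pérez-Marco then found that this obstruction is not the only one.

**Theorem 1.1** ([PM93]; see also [Mi, §11]). *If $\sum q_n^{-1}\log\log q_{n+1}<\infty$, every Cremer point with rotation number $\alpha$ has small cycles. If the series diverges, there are a germ with rotation number $\alpha$ and a neighborhood of $0$ such that every forward orbit contained in this neighborhood accumulates at $0$. Such a germ has a Cremer point without small cycles.*

The dynamics near a Cremer point is organized by invariant continua [PM97]. A compact set is *full* if its complement is connected. A *Siegel continuum* of $f$ is a full continuum $\mathcal C\neq\{0\}$ containing $0$ such that $f$ is univalent near $\mathcal C$ and $f(\mathcal C)=\mathcal C$. At a Cremer point it is called a *hedgehog*. For germs these sets are very diverse. For instance, Biswas [Bw], building on methods of Pérez-Marco and Chéritat [Ch], constructed hedgehogs of positive area and hedgehogs whose fixed point is inaccessible from the complement.

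All these examples are local, and it is a long-standing problem to decide which local phenomena occur for globally defined maps. Milnor [Mi, §11] asks whether a rational map can have a Cremer point without small cycles. As far as we know, no entire example was known either, for any rotation number. In their work on the Brjuno condition for polynomials, Dudko, Luo and Zhang [DLZ] ask, in the context of Siegel disks, whether being entire is enough to exclude the pathologies known for germs.

The usual ways of passing from local to global do not apply here. The straightening theorem [DH] needs a proper map. Analytic conjugacy is too much to ask, since for non-Brjuno $\alpha$ there are germs which are not analytically conjugate to any entire function [Yo]. Runge approximation realizes very general *wandering* dynamics [EL, EMR], but approximating a Cremer germ gives no control of the orbits that stay near $0$ forever.

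Our first result says that, up to quasiconformal conjugacy, being entire imposes no restriction on a Siegel continuum.

**Theorem A.** *Let $\mathcal C$ be a Siegel continuum of $f$ and let $\kappa>1$. There are a transcendental entire function $F$ and a $\kappa$-quasiconformal homeomorphism $h:\mathbb C\to\mathbb C$ fixing $0$ such that $h(\mathcal C)$ is a Siegel continuum of $F$ and*
$$F\circ h=h\circ f\quad\text{on }\mathcal C .$$
*Moreover $F'(0)=f'(0)$, and $\bar\partial h=0$ almost everywhere on $\mathcal C$.*

In particular, entire functions can have hedgehogs of positive area, and hedgehogs with an inaccessible fixed point.

The construction also controls the orbits near $0$ which lie outside the hedgehog. This settles the small cycles problem for entire functions, with the exact arithmetic condition.

**Theorem B.** *Let $\alpha$ be irrational.*

**(a)** *There is an entire function having a Cremer fixed point with rotation number $\alpha$ and without small cycles if and only if*
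$$\sum_n \frac{\log\log q_{n+1}}{q_n}=\infty .$$

**(b)** *There is an entire function having a fixed point with rotation number $\alpha$, each of whose neighborhoods contains a whole attracting cycle, if and only if*
$$\sum_n \frac{\log q_{n+1}}{q_n}=\infty .$$

*In both cases the function can be chosen transcendental.*

It was proved recently that no wandering domain of an entire function has a bounded orbit [DPU, PRW, Ye]. Part (b) shows that the other classical finiteness theorem of rational dynamics has no such extension: a bounded set may contain infinitely many attracting cycles.

Our strategy has parallels in the work of Fagella, Godillon and Jarque [FGJ] on Bishop's example [Bp]. There a map is modified infinitely often, farther and farther from the origin, in order to redirect chosen orbits. Each modification costs a quasiconformal correction close to the identity, and the corrections are summable. The hyperbolic metric in the complement of an invariant set then excludes unexpected behavior. We deal with recurrent orbits, and we do not use quasiconformal folding.

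We embed $\mathcal C$ in a larger Siegel continuum $\mathcal H$ and alternate two surgeries. One pulls a piece of $\mathcal H$ out of a large disk. The other makes the map holomorphic on that disk, by gluing it to a polynomial along an annulus around $\mathcal H$. The gluing can be straightened because every orbit that meets the annulus follows $\mathcal H$ out of the disk. The method gives no information on the singular values or the growth of $F$, and it says nothing about rational maps.

Section 2 collects the facts we need about Siegel continua and quasiconformal maps. The two surgeries are carried out in Section 3. Sections 4 and 5 contain the proofs of Theorems A and B.

## 2. Preliminaries

For a compact set $X\subset\mathbb C$, let $\operatorname{hull}X$ be the union of $X$ and the bounded components of its complement. We use three standard facts.

- A simply connected domain containing $X$ contains $\operatorname{hull}X$.
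- A full continuum has a basis of neighborhoods which are smooth Jordan domains.
- The union of two full compact sets with connected intersection is full (Janiszewski).

We write $\mathbb E=\{|w|>1\}\cup\{\infty\}$.

### 2.1. Siegel continua and circle maps

**Theorem 2.1** ([PM97]).

**(a)** *Let $U\ni0$ be a smooth Jordan domain such that $f$ and $f^{-1}$ are univalent near $\overline U$. Then $f$ has a Siegel continuum which lies in $\overline U$ and meets $\partial U$.*

**(b)** *Let $\mathcal H$ be a Siegel continuum of $f$, and let $\Psi:\mathbb E\to\widehat{\mathbb C}\setminus\mathcal H$ be conformal with $\Psi(\infty)=\infty$. Then $\Psi^{-1}\circ f\circ\Psi$ extends across the unit circle, on which it is an analytic diffeomorphism with rotation number $\alpha$.*

We also use Naishul's theorem [Na]: an orientation-preserving topological conjugacy between holomorphic germs preserves the multiplier of an indifferent fixed point.

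The next lemma is a version of Pérez-Marco's quasi-invariant curves [PM20], which rest on distortion estimates of Denjoy and Yoccoz. We prove the form we need.

**Lemma 2.2.** *Let $\mathcal H$ be a Siegel continuum of $f$, and let $d$ be the hyperbolic distance in $\mathbb C\setminus\mathcal H$. There is $C>0$ with the following property. For every neighborhood $\Omega$ of $\mathcal H$ there are integers $1\le q\le N$ and Jordan domains $D,D^+$, with $\mathcal H\subset D$ and $\overline D\cup f(\overline D)\subset D^+$, such that, writing $A=\overline{D^+}\setminus D$:*

**(a)** *for $0\le j\le N$, the iterate $f^j$ is defined on $\overline{D^+}$ and maps it into $\Omega$;*

**(b)** *$d(z,f^q(z))\le C$ for all $z\in A$;*

**(c)** *for all $z,w\in A$ there is $0\le j\le N$ with $d(f^j(z),w)\le C$.*

*Proof.* The map $\Pi(z)=\Psi(e^{-2\pi iz})$ is a covering of $\mathbb C\setminus\mathcal H$ by the upper half-plane. By Theorem 2.1(b), near $\mathbb R$ we have $f\circ\Pi=\Pi\circ g$, where $g$ lifts an analytic circle diffeomorphism with rotation number $-\alpha$. Fix $M\ge2$ and a horizontal strip around $\mathbb R$ on which $1/M\le|g'|\le M$ and $|g''/g'|\le M$.

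By Denjoy's theorem, $g$ is topologically conjugate to a translation. Let $\nu$ be its invariant probability measure on $\mathbb R/\mathbb Z$. For large $n$ put $q=q_n$ and $N=2q_{n+1}$. Call a closed interval *standard* if its $\nu$-measure is $|q_n\alpha-p_n|$. Images of standard intervals are standard, and their lengths tend to $0$ uniformly as $n\to\infty$. For a standard interval $I$ the following facts are classical [MS, Chapter I].

- The intervals $g^j(I)$, $0\le j<N$, cover $\mathbb R/\mathbb Z$. Any $q_{n+1}$ consecutive ones have disjoint interiors, so their total length is at most $2$.
- Modulo $1$, the intervals $g^{\pm q}(I)$ are adjacent to $I$, one on each side, and $e^{-M}\le(g^q)'\le e^M$ on $\mathbb R$.

By the second fact, two intersecting standard intervals have length ratio at most $M_1=1+2e^M$.

For $x\in\mathbb R$, let $I=[x-r(x),x+r(x)]$ be the standard interval centered at $x$. The function $r$ is continuous and periodic. By the first fact, for $j\le N$,
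$$e^{-2M}|g^j(I)|\le 2r(x)\,(g^j)'(x)\le e^{2M}|g^j(I)|.\tag{1}$$
Put $c=e^{-2M}/(20M)$. We claim that for $|z-x|\le c\,r(x)$ and $j\le N$,
$$\left|\log\frac{(g^j)'(z)}{(g^j)'(x)}\right|\le\frac1{10}.$$
Indeed, suppose this holds for all $k<j$. Then $|g^k(z)-g^k(x)|\le ce^{2M}|g^k(I)|$ by (1). These points lie in the strip when $n$ is large, and the left side above is at most $M\cdot 2ce^{2M}=1/10$. This proves the claim. Hence, for $0<y\le c\,r(x)$ and $j\le N$,
$$g^j(x+iy)=g^j(x)+iy\,(g^j)'(x)(1+\theta),\qquad|\theta|\le\tfrac12.\tag{2}$$

Let $c'=c/(4M^2M_1)$ and define the Jordan domains
$$D=\mathcal H\cup\Pi\{0<y<c'r(x)\},\qquad D^+=\mathcal H\cup\Pi\{0<y<c\,r(x)\}.$$
Let $z=x+iy$ with $0<y\le c'r(x)$. Then (2) gives $\operatorname{Re}g(z)\in g(I)$, so $r(\operatorname{Re}g(z))\ge r(x)/(MM_1)$. Therefore
$$0<\operatorname{Im}g(z)\le2My\le \tfrac c2\,r(\operatorname{Re}g(z)).$$
Thus $f(\overline D)\subset D^+$. For large $n$, (a) follows from (1) and (2).

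To a standard interval $J$ with midpoint $m$ associate the point $m+i|J|$. If $c'r(x)\le y\le c\,r(x)$, then by (1) and (2) the point $g^j(x+iy)$ lies at bounded hyperbolic distance from the point associated to $g^j(I)$. Points associated to intersecting standard intervals are also at bounded distance. Both bounds depend only on $M$. Now (b) holds because $g^q(I)$ meets $I$ modulo $1$, and (c) holds because the intervals $g^j(I)$ cover the circle. ∎

**Definition 2.3.** An *access* to $\mathcal H$ is a path $e:[0,\infty)\to\mathbb C$ such that $e(0)\in\mathcal H$, $e(t)\notin\mathcal H$ for $t>0$, and $e(t)\to\infty$ as $t\to\infty$. We also require $e$ to be smooth near $t=0$, with $e'(0)\ne0$.

If an access avoids a compact set $Y$, then $e(t)\notin\operatorname{hull}(Y\cup\mathcal H)$ for $t>0$.

**Lemma 2.4.** *Let $e$ be an access to $\mathcal H$ avoiding a compact set $Y$.*

**(a)** *For every neighborhood $\Omega$ of $\mathcal H$, the objects in Lemma 2.2 can be chosen together with a compact set $Z$, disjoint from $\operatorname{hull}(Y\cup\mathcal H)$, so that each $z\in A$ satisfies $f^j(z)\in\operatorname{int}Z$ for some $0\le j\le N$.*

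**(b)** *For some $q\ge1$ there is an access avoiding $Y$ which equals $f^q\circ e$ near $t=0$.*

*Proof.* Let $B$ be a disk centered at $e(0)$ and disjoint from $Y$. Apply Lemma 2.2 with a smaller $\Omega$, on which $f$ is injective. Let $w=e(s)$ be the first point of $e$ on $\partial D$, and let $Z$ be the closed $d$-ball of radius $C+1$ about $w$.

As $\Omega$ shrinks to $\mathcal H$, we have $s\to0$. By Koebe's theorem, the $d$-balls of radius $C+1$ centered in $\Omega\setminus\mathcal H$ have Euclidean diameters tending uniformly to $0$. So we may assume $Z\subset B$. Then $Z$ is connected, misses $Y\cup\mathcal H$ and contains $w$. Hence it misses $\operatorname{hull}(Y\cup\mathcal H)$, and (a) follows from Lemma 2.2(c).

By Lemma 2.2(b), $|f^q(z)-z|$ is as small as we wish on $\partial D$, and hence on $\overline D$ by the maximum principle. So we may assume $f^q(e([0,s]))\subset B$. For (b), follow $f^q\circ e$ on $[0,s]$, then a path in $Z$ from $f^q(w)$ to $w$, and then the rest of $e$. ∎

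### 2.2. Other tools

We straighten quasiregular maps in the usual way [Sh, BF].

**Lemma 2.5.** *Let $G$ be quasiregular on a domain $V$. Let $\mu$ be a Beltrami coefficient on $\mathbb C$ with $\|\mu\|_\infty<1$ and $G^*\mu=\mu$ a.e. on $V$. Let $h$ be the quasiconformal homeomorphism of $\mathbb C$ with coefficient $\mu$ fixing $0$ and $1$. Then $h\circ G\circ h^{-1}$ is holomorphic on $h(V)$. As $\|\mu\|_\infty\to0$, the map $h$ tends to the identity uniformly in the spherical metric.*

**Lemma 2.6.** *Let $f$ be continuous on a compact set $Q$, and suppose that no forward orbit of $f$ stays in $Q$. Then the same holds for every map sufficiently close to $f$ uniformly on $Q$.*

*Proof.* Otherwise a diagonal limit of orbits of maps converging to $f$ would be an orbit of $f$ in $Q$. ∎

The last tool moves one end of an arc to the other end by an almost conformal map. It is close in spirit to the exposing of boundary points by Forstnerič and Wold [FW].

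**Lemma 2.7.** *Let $\gamma$ be a Jordan arc from $x$ to $y$ which is smooth and regular near $x$. Let $E$ be a compact neighborhood of $\gamma$ and let $\kappa>1$. There are a closed subarc $\sigma\subset\gamma\setminus\{x\}$ and a smooth $\kappa$-quasiconformal embedding $\Theta:\mathbb C\setminus\sigma\to\mathbb C$ such that $\Theta(x)=y$ and $\Theta=\mathrm{id}$ outside $E$.*

*Proof.* Let $\Phi:\widehat{\mathbb C}\setminus\gamma\to\mathbb E$ be conformal, fixing $\infty$ with positive derivative. Since $x$ is an endpoint of $\gamma$, $\Phi(z)$ tends to a point $\xi$ of the unit circle as $z\to x$. Put
$$S_n=\Phi^{-1}\bigl\{(1+\tfrac1n)w:\ |w|=1,\ |w-\xi|\ge\tfrac1n\bigr\},$$
and let $\Phi_n:\widehat{\mathbb C}\setminus S_n\to\mathbb E$ be normalized in the same way. The arcs $S_n$ converge to $\gamma$ in the Hausdorff metric. By the kernel theorem, $\Phi_n\to\Phi$ and $\Phi_n^{-1}\to\Phi^{-1}$ locally uniformly.

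We first show that $\Phi_n(y)\to\xi$. The maps $u_n(w)=\Phi_n(\Phi^{-1}((1+\frac1n)w))$ are univalent self-maps of $\mathbb E$. They omit $\Phi_n(y)$ and converge to the identity. By reflection, $u_n$ extends univalently to the complement of the arc $\{|w|=1,\ |w-\xi|\le1/n\}$, and it still omits $\Phi_n(y)$. Away from $0$, $2$ and $\infty$, the extension omits $0$, $u_n(2)$ and $\infty$. By Montel's theorem, $u_n\to\mathrm{id}$ locally uniformly on $\widehat{\mathbb C}\setminus\{\xi\}$. So the image of $u_n$ eventually contains any given compact subset of $\widehat{\mathbb C}\setminus\{\xi\}$, and $\Phi_n(y)\to\xi$.

Prolong $\gamma$ smoothly beyond $x$. For large $n$ the added piece contains a point $z_n$ with $|\Phi(z_n)|=|\Phi_n(y)|$, and $z_n\to x$. Then $\omega_n=\Phi_n(y)/\Phi(z_n)\to1$. The map $a_n=\Phi_n^{-1}(\omega_n\Phi)$ is univalent on $\widehat{\mathbb C}\setminus\gamma$, sends $z_n$ to $y$, and tends locally uniformly to the identity.

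Take smooth Jordan domains $\gamma\subset O_1\Subset O_2\Subset\operatorname{int}E$. Let $\chi$ be a smooth cutoff equal to $1$ on $O_2$ and supported in $\operatorname{int}E$. Put $b_n=\chi a_n+(1-\chi)\,\mathrm{id}$ on $\mathbb C\setminus\gamma$. This map is univalent on $O_2\setminus\gamma$, and it tends to the identity in $C^1$ outside $O_1$. It sends $O_1\setminus\gamma$ inside the curve $a_n(\partial O_1)$. So for large $n$ it is a smooth embedding, and its dilatation tends to $1$.

Finally, fix a smooth vector field supported in a small disk about $x$ inside $E$, tangent to the prolonged arc and nonzero at $x$. Its flow gives diffeomorphisms $\tau_n\to\mathrm{id}$ in $C^1$ with $\tau_n(x)=z_n$. For large $n$, take $\sigma=\tau_n^{-1}(\gamma)$ and $\Theta=b_n\circ\tau_n$. ∎

By injectivity, $\Theta(E\setminus\sigma)\subset E$.

## 3. The two surgeries

### 3.1. Models

Let $K$ be a closed Jordan domain. A *model over $K$* is a triple $(f,\mathcal H,\mathcal C)$ such that

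- $f$ is holomorphic on a simply connected domain $U\supset K\cup\mathcal H$;
- $\mathcal C\subset\mathcal H$ are Siegel continua of $f$, and $\mathcal C\subset\operatorname{int}K$.

The set $\mathcal C$ will be preserved, while $\mathcal H$ will be stretched. Let $\rho_K(f)$ be the supremum of the $r\ge0$ such that $\{|z|\le r\}\subset K$ and every forward orbit contained in $\{|z|\le r\}$ satisfies $\liminf|f^n(z)|=0$. This number does not decrease when $K$ grows.

**Definition 3.1.** A model $(\tilde f,\tilde{\mathcal H},\tilde{\mathcal C})$ is an *$\varepsilon$-perturbation over $K$* of $(f,\mathcal H,\mathcal C)$ if both are models over $K$ and the following hold.

**(i)** $|\tilde f-f|<\varepsilon$ on $K$, $\tilde f'(0)=f'(0)$, and the germs of $\tilde f$ and $f$ at $0$ are topologically conjugate.

**(ii)** There is a $(1+\varepsilon)$-quasiconformal homeomorphism $h$ of $\mathbb C$, fixing $0$ and spherically $\varepsilon$-close to the identity, such that $\tilde{\mathcal C}=h(\mathcal C)$, $\tilde f\circ h=h\circ f$ on $\mathcal C$, and $\bar\partial h=0$ a.e. on $\mathcal C$.

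**(iii)** $\rho_K(\tilde f)\ge\rho_K(f)-\varepsilon$.

An $\varepsilon'$-perturbation of an $\varepsilon$-perturbation is an $(\varepsilon+\varepsilon'+\varepsilon\varepsilon')$-perturbation.

For the rest of this section, $(f,\mathcal H,\mathcal C)$ is a model over $K$, $K'\supset K$ is a closed disk, and $\varepsilon>0$.

### 3.2. Enlarging the domain

**Proposition 3.2.** *If $\mathcal H\not\subset K'$, there is an $\varepsilon$-perturbation over $K$ which is a model over $K'$ and satisfies $\tilde{\mathcal H}\not\subset K'$.*

*Proof.* The radial ray from a point of $\mathcal H$ farthest from the center of $K'$ is an access avoiding $K'$. Apply Lemma 2.4(a) with $Y=K'$ and with a neighborhood $\Omega\subset U$ on which $f$ is univalent. This gives $D$, $D^+$, $A$, $N$ and $Z$. Choose a simply connected domain $V\supset\operatorname{hull}(K'\cup\mathcal H)$ disjoint from $Z$.

By Runge's theorem there are nonconstant polynomials $P_n\to f$ locally uniformly on $U$. Let $\chi$ be a smooth cutoff equal to $1$ near $\overline D$ and supported in $D^+$. Define on $\mathbb C$
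$$G_n=\chi f+(1-\chi)P_n .$$
Then $G_n=f$ on $D$, $G_n$ is holomorphic outside $A$, and $G_n\to f$ in $C^1$ on compact subsets of $U$. Since $f'\neq0$ on $A$, for large $n$ the map $G_n$ is $\kappa_n$-quasiregular, with $\kappa_n\to1$. By compactness, for large $n$,
$$\text{the $G_n$-orbit of each point of $A$ reaches $Z$ in at most $N$ steps.}\tag{3}$$
So an orbit visits $A$ at most $N$ times before it first leaves $V$. An orbit that never leaves $V$ never visits $A$.

If the orbit of $z\in V$ first leaves $V$ at time $m$, let $\mu_n(z)$ be the Beltrami coefficient of $G_n^m$ at $z$. Put $\mu_n=0$ at all other points of $\mathbb C$, and in particular on $\mathcal H$. Then $G_n^*\mu_n=\mu_n$ a.e. on $V$, and $\mu_n$ has dilatation at most $\kappa_n^N\to1$. Lemma 2.5 gives $h_n\to\mathrm{id}$ such that $f_n=h_n\circ G_n\circ h_n^{-1}$ is holomorphic on $h_n(V)$.

The map $h_n$ conjugates $f$ to $f_n$ near $\mathcal H$, so $f_n'(0)=f'(0)$ by Naishul's theorem. For large $n$, the triple $(f_n,h_n(\mathcal H),h_n(\mathcal C))$ is a model over $K'$ satisfying (i) and (ii), and $h_n(\mathcal H)\not\subset K'$.

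It remains to check (iii). Let $0<r<\rho_K(f)$ and $B=\{|z|\le r\}$. No orbit of $f$ stays in $B\setminus D$. By Lemma 2.6, for large $n$ every $G_n$-orbit contained in $B$ enters $D$. Such an orbit cannot leave $D$ afterwards: it would land in $A$, and then by (3) in $Z$, which is disjoint from $B$. So its tail is an orbit of $f$ in $B$, and therefore accumulates at $0$. Since $h_n\to\mathrm{id}$, we get $\liminf\rho_K(f_n)\ge r$. ∎

### 3.3. Stretching the continuum

**Proposition 3.3.** *If $\mathcal H\not\subset K$, there is an $\varepsilon$-perturbation over $K$ with $\tilde{\mathcal H}\not\subset K'$.*

To move a point of $\mathcal H$ without changing $f$ on $K$, we must also move its preimages, back to a moment when the orbit was outside $K$. We argue by induction on the number of these preimages.

Say that a model *has gap $L\ge1$* if there are accesses $e_0,e_L$ to $\mathcal H$, both avoiding $K$, such that $e_L=f^L\circ e_0$ near $t=0$ and the points
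$$x_j=f^j(e_0(0)),\qquad 0\le j\le L,$$
are distinct. Proposition 3.3 follows from Lemma 3.4 and at most $L$ applications of Lemma 3.5.

**Lemma 3.4.** *If $\mathcal H\not\subset K$, the model has a gap.*

*Proof.* Follow a path in $\mathbb C\setminus K$ from $\infty$ to $\mathcal H$, and let $x$ be its first point in $\mathcal H$. Take a disk $B$ about $x$ disjoint from $K$, and a nondegenerate continuum $Q\subset\mathcal H\cap B$. The set $B\setminus\operatorname{hull}(K\cup\mathcal H)$ is open and nonempty. Choose $b$ in it so that $Q$ does not lie on a line through $b$.

The segments from $b$ to $Q$ have uncountably many directions. Their first points in $\mathcal H$ thus form an uncountable set, and each is the initial point of an access avoiding $K$. No iterate of $f$ is the identity, so $\mathcal H$ contains only countably many periodic points. Choose one of these accesses with a nonperiodic initial point and apply Lemma 2.4(b). The points $x_j$ are distinct because $f$ is injective on $\mathcal H$. ∎

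**Lemma 3.5.** *If the model has gap $L$, there is an $\varepsilon$-perturbation over $K$ which either satisfies $\tilde{\mathcal H}\not\subset K'$ or has a gap smaller than $L$.*

*Proof.* **Step 1. A chain of arcs.** Let $Y_\delta$ be the closed $\delta$-neighborhood of $K\cup\{x_1,\dots,x_{L-1}\}$. Fix $\delta>0$ so small that $Y_{2\delta}\subset U$ and both accesses avoid $Y_{2\delta}$. Put
$$X_1=\operatorname{hull}(\mathcal H\cup Y_\delta),\qquad X_2=\operatorname{hull}(\mathcal H\cup Y_{2\delta}).$$
These are full continua in $U$, and $X_1\setminus\mathcal H\subset\operatorname{int}X_2$. The accesses meet $X_2$ only at their initial points.

Choose a Jordan arc $\gamma:[0,1]\to\mathbb C$ which equals $e_L$ near $0$, with $\gamma((0,1])\cap X_2=\emptyset$ and $\gamma(1)\notin K'$. We also make $\gamma((0,1])$ avoid the finitely many points $f^k(v)$, where $1\le k<L$, $f'(v)=0$ and $v,\dots,f^{k-1}(v)\in X_1$.

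Put $\gamma_L=\gamma$ and consider lifts
$$f\circ\gamma_j=\gamma_{j+1},\qquad\gamma_j(0)=x_j\qquad(1\le j<L).$$
Let $t_*$ be the supremum of the $t\le1$ for which all these lifts exist on $[0,t]$ with values in $\operatorname{int}X_1$. Then $t_*>0$, and $t_*=1$ if $L=1$. The lifts extend continuously to $t_*$, since $X_1$ is compact and $f$ has discrete fibers. They contain no critical points, by the choice of $\gamma$ and because $f$ is univalent near $\mathcal H$. Hence one of two cases occurs:

- **Case 1:** $t_*=1$.
- **Case 2:** $t_*<1$, and $\gamma_k(t_*)\in\partial X_1$ for some $1\le k<L$.

From now on all the arcs are restricted to $[0,t_*]$, and $y=\gamma(t_*)$.

Each $\gamma_j$ is a Jordan arc, because $f^{L-j}\circ\gamma_j=\gamma$. It meets $\mathcal H$ only at $x_j$, because $f(\mathcal H)=\mathcal H$. The arcs are pairwise disjoint. Indeed, if $\gamma_i$ met $\gamma_j$ with $i<j$, then $\gamma_{i+L-j}\subset X_1$ would meet $\gamma$. This could only happen at $x_L$, which would force $x_{i+L-j}=x_L$.

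**Step 2. Neighborhoods.** The map $f^{L-j}$ is injective on $\gamma_j$ and has no critical points there, so it is univalent near $\gamma_j$. On a thin open neighborhood $T$ of $\gamma$ we obtain inverse branches $\varphi_j:T\to T_j$, with $\varphi_L=\mathrm{id}$ and $f\circ\varphi_j=\varphi_{j+1}$.

Take a small disk $T_0\Subset U$ about $x_0$ such that $\overline{T_0}\cap f^{-1}(\gamma_1)$ lies in $e_0$. No $x_j$ lies in $\mathcal C$, since $x_L\notin K$. Shrinking $T$ and $T_0$, we may assume that:

- $\overline{T_0},T_1,\dots,T_L$ are pairwise disjoint and miss $\mathcal C$;
- $T_j\subset\operatorname{int}X_2$ for $1\le j<L$, while $T_0$ and $T_L$ miss $Y_{2\delta}$;
- $\varphi_j(T\cap\mathcal H)=T_j\cap\mathcal H$ for $1\le j\le L$.

In Case 2 we make one more choice. Take a disk $B\subset T$ about $y$, disjoint from $X_1$, such that $\varphi_k(B)$ misses $Y_{\delta/2}$. Since $\varphi_k(y)\in\partial X_1$, there is $b\in B$ with $\varphi_k(b)\notin X_1$. Both $b$ and $\varphi_k(b)$ lie outside the full set $X_1\cup\gamma$. Join them to $\infty$ by paths $\beta$ and $\beta'$ outside this set. These paths miss all the $\gamma_j$.

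In both cases $\mathcal H\cap f^{-1}(\gamma_j)=\{x_{j-1}\}$. So there is a neighborhood $\Omega\Subset U$ of $\mathcal H$ with $\overline\Omega\cap f^{-1}(\gamma_j)\subset T_{j-1}$ for $1\le j\le L$. Apply Lemma 2.4(a) to $\Omega$, $e_L$ and $Y_{2\delta}$. We get $D$, $D^+$, $A$, $N$ and $Z$, with $Z\cap X_2=\emptyset$.

For a compact neighborhood $E\subset T$ of $\gamma$, put $E_j=\varphi_j(E)$ for $1\le j\le L$, and $E_0=\overline{T_0}\cap f^{-1}(E_1)$. Choose $E$ so thin that
$$\overline\Omega\cap f^{-1}(E_j)\subset T_{j-1}\qquad(1\le j\le L),\tag{4}$$
$$X_2\cap E_L\subset D,\qquad X_2\cap E_0\subset D\cap T_0,\tag{5}$$
and, in Case 2, so that $E_1,\dots,E_L$ miss $\beta\cup\beta'$. This is possible by compactness, since all these conditions hold with $\gamma$ in place of $E$.

**Step 3. The quasiregular map.** Let $\kappa>1$. None of the choices made so far depends on $\kappa$. Lemma 2.7, applied to $\gamma$ and $E$, gives an arc $\sigma_L$ and an embedding $\Theta_L$ with $\Theta_L(x_L)=y$.

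Put $\sigma_j=\varphi_j(\sigma_L)$ and $\Sigma=\sigma_1\cup\dots\cup\sigma_L$, so that $\Sigma\cap\mathcal H=\emptyset$. Let $\Theta_j=\varphi_j\circ\Theta_L\circ\varphi_j^{-1}$ on $T_j\setminus\sigma_j$, extended by the identity outside $T_j$. Let $\Theta:\mathbb C\setminus\Sigma\to\mathbb C$ equal $\Theta_j$ on $T_j\setminus\sigma_j$ for $1\le j\le L$, and the identity elsewhere. It is a smooth $\kappa$-quasiconformal embedding.

The compact sets
$$Z,\qquad\sigma_L,\qquad\overline{T_0}\cap f^{-1}(\sigma_1),\qquad E_L\setminus D,\qquad E_0\setminus(D\cap T_0)$$
are disjoint from $X_2$. For the third this follows from the choice of $T_0$, and for the last two from (5). Let $V$ be a simply connected domain with $X_2\subset V\subset U$ which misses all five. Define
$$\hat f=\begin{cases}\Theta_1\circ f&\text{on }V\cap T_0,\\ f&\text{on }V\setminus T_0.\end{cases}$$
The two formulas agree near $V\cap\partial T_0$, because $V\cap E_0\subset T_0$. So $\hat f$ is quasiregular. Now put
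$$V^*=\Theta_L(V),\qquad G=\hat f\circ\Theta_L^{-1}:V^*\to\mathbb C .$$
The domain $V^*$ is simply connected. It contains $Y_{2\delta}$, the sets $T_1,\dots,T_{L-1}$, and $\Theta(\mathcal H)$. We have $G=f$ outside the relatively closed set $\Theta_L(V\cap(E_0\cup E_L))$. In particular $G=f$ on $Y_{2\delta}$ and on $T_1,\dots,T_{L-1}$.

We claim that
$$f(w)\notin\Sigma\quad\text{and}\quad G(\Theta(w))=\Theta(f(w))\qquad\text{for all }w\in(\Omega\cap V)\setminus\Sigma.\tag{6}$$
If $w\in T_j$ with $1\le j<L$, this follows from $f\circ\varphi_j=\varphi_{j+1}$. Otherwise $\Theta(w)=\Theta_L(w)$, so $G(\Theta(w))=\hat f(w)$. By (4), $f(w)\notin E_j$ for $j\ge2$, and $f(w)\in E_1$ only if $w\in T_0$. In that event $f(w)\notin\sigma_1$, by the choice of $V$. Hence $\hat f(w)=\Theta(f(w))$, which proves (6).

**Step 4. Straightening.** Consider the open set
$$W_0=\{f^m(w):\ w\in D,\ m\ge0,\ \ w,f(w),\dots,f^{m-1}(w)\in V\}.$$
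An orbit leaving $D$ lands in $A$. It then reaches $Z$, which lies outside $V$, within $N$ further steps. By Lemma 2.2(a), $W_0\subset\Omega$.

Let $W=\Theta(W_0\setminus\Sigma)$. Note that $\Theta(w)\in V^*$ implies $w\in V$. So (6) gives
$$G(W\cap V^*)\subset W,\qquad\Theta^{-1}\circ G=f\circ\Theta^{-1}\ \text{ on }W\cap V^*.$$
Since $V\cap(E_0\cup E_L)\subset D$, the set $\Theta_L(V\cap(E_0\cup E_L))$ lies in $W$. Thus $G$ is holomorphic near every point of $V^*\setminus W$.

On $W$, let $\mu$ be the Beltrami coefficient of $\Theta^{-1}$. If the $G$-orbit of $z\in V^*\setminus W$ stays in $V^*$ until it first enters $W$, at time $m$, put $\mu(z)=((G^m)^*\mu)(z)$. This is a holomorphic pullback. Put $\mu=0$ elsewhere. Then $G^*\mu=\mu$ a.e. on $V^*$, and $\mu$ has dilatation at most $\kappa$. With $h$ given by Lemma 2.5, set
$$\tilde f=h\circ G\circ h^{-1}\ \text{ on }h(V^*),\qquad\tilde{\mathcal H}=h(\Theta(\mathcal H)),\qquad\tilde{\mathcal C}=h(\mathcal C).$$

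The map $h\circ\Theta$ is conformal near $\mathcal H$, where it conjugates $f$ to $\tilde f$. It equals $h$ near $\mathcal C$. So $\tilde{\mathcal C}\subset\tilde{\mathcal H}$ are Siegel continua of $\tilde f$, and $\tilde f'(0)=f'(0)$. Moreover $\tilde f\circ h=h\circ f$ on the fixed neighborhood $Y_{2\delta}$ of $K$, and $h\to\mathrm{id}$ as $\kappa\to1$. Hence (i), (ii) and (iii) hold when $\kappa$ is close to $1$.

**Step 5. The new gap.** In Case 1 we have $y\notin K'$. For $\kappa$ close to $1$, the point $h(y)\in\tilde{\mathcal H}$ also lies outside $K'$, and we are done.

In Case 2, let $\mathcal H^*=\Theta(\mathcal H)$. This set contains $y$ and misses $\beta\cup\beta'$. It satisfies $\varphi_j(\mathcal H^*\cap T)=\mathcal H^*\cap T_j$ for $1\le j\le L$. Let $x^*$ be the first point of $\mathcal H^*$ on the segment from $b$ to $y$. Consider the two paths
$$\varphi_k([x^*,b])\text{ followed by }\beta',\qquad[x^*,b]\text{ followed by }\beta .$$
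Each meets $\mathcal H^*$ only at its initial point, and both avoid $Y_{\delta/2}$. Near the initial point, $G^{L-k}$ maps the first onto the second. The points $\varphi_j(x^*)$, $k\le j\le L$, are distinct.

For $\kappa$ close to $1$ we have $K\subset h(Y_{\delta/2})$, so the images of the two paths under $h$ avoid $K$. They are smooth and regular near their initial points, because $h=(h\circ\Theta)\circ\Theta^{-1}$ is a diffeomorphism near $\mathcal H^*$. Thus the new model has gap $L-k<L$. ∎

## 4. Proof of Theorem A

Let $\mathcal C$ be a Siegel continuum of $f$. Choose a smooth Jordan domain $U_0\supset\mathcal C$ such that $f$ and $f^{-1}$ are univalent near $\overline{U_0}$. Choose a closed Jordan domain $K_0\subset U_0$ with $\mathcal C\subset\operatorname{int}K_0$.

Theorem 2.1(a) gives a Siegel continuum $\mathcal C'\subset\overline{U_0}$ which meets $\partial U_0$. A univalent map on a simply connected domain sends hulls to hulls, so $\mathcal H_0=\operatorname{hull}(\mathcal C\cup\mathcal C')$ is a Siegel continuum. Thus $(f_0,\mathcal H_0,\mathcal C_0)=(f,\mathcal H_0,\mathcal C)$ is a model over $K_0$ with $\mathcal H_0\not\subset K_0$. Fix closed disks $K_1\subset K_2\subset\cdots$ which contain $K_0$ and exhaust $\mathbb C$.

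**Lemma 4.1.** *Let $(f_n,\mathcal H_n,\mathcal C_n)$ be a model over $K_n$ with $\mathcal H_n\not\subset K_n$, and let $\varepsilon_n>0$. There is a model $(f_{n+1},\mathcal H_{n+1},\mathcal C_{n+1})$ over $K_{n+1}$ which is an $\varepsilon_n$-perturbation of it over $K_n$, such that $\mathcal H_{n+1}\not\subset K_{n+1}$ and $f_{n+1}$ is not a polynomial.*

*Proof.* Propositions 3.3 and 3.2, applied in this order, give everything except the last condition. Suppose that the resulting map is a polynomial $P$. Let $m(z)=z/(1-tz)$, where $t\neq0$ is small and $P(1/t)\ne1/t$. The rational map $m\circ P\circ m^{-1}$ does not fix $\infty$, so it is not a polynomial. On a fixed large disk it is an arbitrarily small perturbation of $P$. The homeomorphism required in (ii) is obtained by interpolating between $m$ and the identity outside that disk. ∎

We apply Lemma 4.1 recursively. Once $f_n$ is known, we choose a tolerance $\delta_n>0$, and then take
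$$\varepsilon_n<2^{-n-1}\min(\delta_0,\dots,\delta_n).$$
The maps $f_n$ converge locally uniformly to an entire function $F$ with $F(0)=0$, $F'(0)=f'(0)$ and
$$|F-f_n|<\delta_n\quad\text{on }K_n\qquad(n\ge0).\tag{7}$$

For $n\ge1$, some Taylor coefficient of $f_n$ at $0$ of order greater than $n$ is nonzero. We take $\delta_n$ so small that, by (7) and Cauchy's estimates, the same coefficient of $F$ is nonzero. Then $F$ is transcendental.

Let $h_n$ be the homeomorphism in Definition 3.1(ii) for the passage from $f_n$ to $f_{n+1}$. The compositions $h_n\circ\dots\circ h_0$ form a uniform Cauchy sequence in the spherical metric. Their dilatations are at most $\prod(1+\varepsilon_k)\le e^{\delta_0}$. For small $\delta_0$, they therefore converge to a $\kappa$-quasiconformal homeomorphism $h$ of $\mathbb C$ which fixes $0$ and is $\delta_0$-close to the identity.

The map $h_n\circ\dots\circ h_0$ conjugates $f$ on $\mathcal C$ to $f_{n+1}$ on $\mathcal C_{n+1}$. In the limit, $F\circ h=h\circ f$ on $\mathcal C$.

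The Beltrami coefficient of $h_n\circ\dots\circ h_0$ vanishes a.e. on $\mathcal C$. The map $h$ is obtained from it by postcomposing with a map of dilatation at most $\prod_{k>n}(1+\varepsilon_k)$, which tends to $1$. Hence $\bar\partial h=0$ a.e. on $\mathcal C$.

Finally, fix in advance a neighborhood $O\Subset\operatorname{int}K_0$ of $\mathcal C$. Since $f$ is univalent near $K_0$, for small $\delta_0$ the function $F$ is univalent on $O$ and $h(\mathcal C)\subset O$. So $h(\mathcal C)$ is a Siegel continuum of $F$. ∎

**Remark 4.2.** The origin is a Siegel point exactly when it is an interior point of the Siegel continuum. So if $\mathcal C$ is a hedgehog, then so is $h(\mathcal C)$. Quasiconformal homeomorphisms preserve both positivity of area and accessibility. This transfers the examples of [Bw] to entire functions, as stated in the introduction.

## 5. Proof of Theorem B

The necessity of the condition in (a) is the first half of Theorem 1.1. In (b) it follows from the Siegel–Brjuno theorem, since a Siegel point has no small cycles. For sufficiency we run the construction of Section 4, with further restrictions on the tolerances $\delta_n$.

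**Proof of (a).** Suppose that $\sum q_n^{-1}\log\log q_{n+1}=\infty$. Let $f$ be the germ given by Theorem 1.1, and let $\mathcal C$ be a hedgehog of $f$, given by Theorem 2.1(a). Then $\rho:=\rho_{K_0}(f)>0$. Take $\delta_0<\rho/2$. By Definition 3.1(iii),
$$\rho_{K_n}(f_n)\ge\rho-\sum_k\varepsilon_k>\rho/2\qquad\text{for all }n.$$
So for $n\ge1$ no forward orbit of $f_n$ stays in the compact set
$$Q_n=\{1/n\le|z|\le\rho/2\}.$$
By Lemma 2.6 and (7), we can choose $\delta_n$ so small that no forward orbit of $F$ stays in $Q_n$.

Consequently, every forward orbit of $F$ contained in $\{|z|\le\rho/2\}$ comes arbitrarily close to $0$. This disk therefore contains no periodic orbit other than $\{0\}$. Nor does it contain an invariant Jordan curve surrounding $0$, so $F$ is not linearizable. The origin is a Cremer point of $F$ with rotation number $\alpha$ and without small cycles. ∎

**Proof of (b).** Suppose that $\sum q_n^{-1}\log q_{n+1}=\infty$. The same holds for $-\alpha$. By Yoccoz's theorem [Yo], [Mi, §11], the polynomial $P(z)=e^{-2\pi i\alpha}z+z^2$ has small cycles at $0$. A quadratic polynomial has at most one non-repelling cycle in $\mathbb C$ (see [Sh]), so all these cycles are repelling.

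Let $f$ be the local inverse of $P$ fixing $0$. It has rotation number $\alpha$, and every neighborhood of $0$ contains an attracting cycle of $f$. Start the construction from a hedgehog of $f$.

By Definition 3.1(i), each $f_n$ is topologically conjugate to $f$ near $0$. So for $n\ge1$ it has an attracting cycle in $\{|z|<1/n\}\cap\operatorname{int}K_0$. Attracting cycles persist under small perturbations. By (7), we can therefore choose $\delta_n$ so that $F$ has an attracting cycle in the same set. ∎
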